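\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qtn}[thm]{Question}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\gam}{\gamma}
\newcommand{\Gam}{\Gamma}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\Del}{\Delta}

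\title[Arithmeticity without finiteness assumptions]{Arithmeticity and Totally Geodesic Submanifolds without Finiteness Assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a complete hyperbolic $n$-manifold, $n\ge4$, with Zariski dense holonomy, and suppose that it contains a totally geodesic hypersurface $N$ of finite volume. Nothing is assumed about the volume or the ends of $M$, and $\pi_1(M)$ may be infinitely generated. We prove that either $M$ covers an arithmetic orbifold, or the properly immersed totally geodesic submanifolds of dimension at least $3$ can cross $N$ only within finitely many totally geodesic submanifolds of $N$. Consequently, a hyperbolic $n$-manifold in which the finite volume totally geodesic hypersurfaces have dense union covers an arithmetic orbifold. We also show, for hypersurfaces and $n\ge4$, that Miller's arithmeticity theorem for manifolds with Fuchsian ends holds in the presence of cusps. The proofs rest on a superrigidity theorem obtained from a maximum principle.
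\end{abstract}

\maketitle

\section{Introduction}

Throughout, $n\ge4$, $\Gam$ is a discrete subgroup of $\SO_0(n,1)$, and $M=\Gam\backslash\bbH^n$. A \emph{geodesic submanifold} of a hyperbolic manifold or orbifold is a complete, connected, properly immersed, totally geodesic suborbifold of positive codimension. Its volume may be infinite. A geodesic submanifold $\Sigma$ \emph{crosses} a geodesic hypersurface $N$ if a lift of $\Sigma$ to $\bbH^n$ meets a lift of $N$ without lying in it. The image in $N$ of such an intersection is a \emph{slice} of $\Sigma$. We prove the following.

\begin{thm}\label{thm:main}
Let $\Gam<\SO_0(n,1)$ be discrete and Zariski dense, and suppose that $M$ contains a geodesic hypersurface $N$ of finite volume. The following are equivalent.
\begin{enumerate}
\item The group $\Gam$ is contained in an arithmetic lattice.
\item The tangent spaces of the geodesic hypersurfaces of $M$ are dense among all tangent hyperplanes.
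\item No finite union of geodesic submanifolds of $N$ contains the slices of all geodesic submanifolds of $M$ of dimension at least $3$.
\end{enumerate}
\end{thm}

Reid and McMullen asked whether an abundance of geodesic submanifolds is always caused by arithmeticity. Bader, Fisher, Miller, and Stover showed that it is when $\Gam$ is a lattice \cite{BFMS}, as did Margulis and Mohammadi for closed $3$-manifolds \cite{MM}. In infinite volume some hypothesis is needed, since every plane whose boundary misses the limit set is properly immersed. Work in that setting has relied on control of all the ends of $M$. This is so for the orbit closure theorems of McMullen--Mohammadi--Oh, Benoist--Oh, and Lee--Oh \cite{MMO,BO,LO}, and for the finiteness theorem of Lee and Oh for submanifolds inside the convex core \cite{LO2}.

The closest earlier result is a recent theorem of Miller \cite{Miller}, which answers a question of Oh. He proved that a convex cocompact manifold with Fuchsian ends covers an arithmetic manifold if infinitely many maximal geodesic submanifolds of dimension at least $2$ meet its core. Theorem \ref{thm:main} shows that from dimension $3$ on, a single hypersurface of finite volume is enough to detect arithmeticity. It need not be embedded, compact, or a boundary component of the core, and the rest of $M$ is arbitrary. The traces of $\Gam$ are not even assumed to be algebraic. Unlike Miller's theorem, ours says nothing about geodesic surfaces, and in this generality it is false for them (Example \ref{ex:surfaces}). It also does not replace the theorem of \cite{BFMS}, which we apply to $N$.

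Here are two applications. The first has no hypothesis on $M$ at all.

\begin{cor}\label{cor:dense}
Suppose that a finite volume geodesic hypersurface of $M$ lies in the closure of the union of the other ones. Then $M$ covers an arithmetic orbifold. In particular, this holds if the finite volume geodesic hypersurfaces have dense union in $M$.
\end{cor}

Recall that $M$ has \emph{Fuchsian ends} if its convex core has nonempty interior and nonempty totally geodesic boundary. Miller expects his theorem to hold for geometrically finite manifolds with Fuchsian ends, and he points out that cusps obstruct several steps of his proof \cite[\S1]{Miller}. We confirm this for hypersurfaces when $n\ge4$.

\begin{cor}\label{cor:ends}
Let $M$ be geometrically finite with Fuchsian ends, possibly with cusps. Then infinitely many geodesic hypersurfaces meet the convex core if and only if $M$ covers an arithmetic orbifold.
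\end{cor}

Like \cite{BFMS,MM,Miller}, we follow Margulis \cite{Margulis} and deduce arithmeticity from a statement about Galois conjugates. Let $\fg$ be the complexified Lie algebra of $\SO_0(n,1)$. Field isomorphisms are applied to matrices entry by entry.

\begin{thm}\label{thm:super}
In the setting of Theorem \ref{thm:main}, suppose that $\Gam$ is finitely generated and that (3) holds. Let $\Omega$ be $\bbC$ or $\overline{\bbQ}_p$, and let $\sigma:\bbC\to\Omega$ be an isomorphism of fields. Then either $\sigma(\Gam)$ is bounded, or $\Omega=\bbC$ and there is $\chi\in\Aut(\fg)$ with $\Ad\sigma(\gam)=\chi\circ\Ad\gam\circ\chi^{-1}$ for all $\gam\in\Gam$.
\end{thm}

The earlier superrigidity theorems begin with equidistribution of the submanifolds in the frame bundle of $M$. For a general $\Gam$ there is no measure classification, and not even ergodicity, on which to base such an argument. We use dynamics only inside $N$. By \cite{BFMS} the dichotomy in Theorem \ref{thm:super} holds for $\pi_1(N)$, and we show that each alternative spreads to $\Gam$:
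\begin{enumerate}
\item Boundedness spreads by a maximum principle. To a lift of a geodesic submanifold we attach the Galois conjugate of the orthogonal projection onto it. Among the lifts that cross a fixed lift of $N$ in general position we choose one for which this matrix is largest, and we study limits of these extremal lifts. This is \S\ref{ssec:bounded}.
\item Extendability spreads because the slices define an equivariant map on the space of planes that is locally rational. This is \S\ref{ssec:extends}.
\end{enumerate}

Studying a plane through its intersections with a geodesic hypersurface is an idea found in \cite{MMO,FLMS}. Miller \cite{Miller} applies Ratner's theorem to the slices on the boundary of the core, and he compares two boundary lifts to identify the subspace that carries a family of planes. Step 2 in \S\ref{ssec:bounded} is a topological relative of that comparison.

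\section{Notation}

Let $V=\bbR^{n+1}$ carry the standard form $\langle\,,\rangle$ of signature $(n,1)$, and set $G=\SO_0(n,1)$. A \emph{plane} is a nonempty totally geodesic subspace $x\subseteq\bbH^n$ of any dimension. We write $V_x$ for its linear span and $P_x$ for the orthogonal projection onto $V_x$. The identity component of the subgroup of $G$ fixing $V_x^\perp$ pointwise is $L_x\cong\SO_0(\dim x,1)$, and $\fl_x$ is its complexified Lie algebra. The $m$-planes form a homogeneous space, in which those meeting a given compact subset of $\bbH^n$ form a compact set. A plane is \emph{closed} if its $\Gam$-orbit is locally finite. The closed planes other than $\bbH^n$ are the lifts of geodesic submanifolds. A plane is closed whenever its stabilizer acts on it with finite covolume \cite[Thm.\ 1.13]{Raghunathan}.

After conjugating $\Gam$, we assume that $N$ lifts to the coordinate hyperplane $W$ with unit normal vector $w$. Put $L=L_W$, $\fl=\fl_W$, and $W_\gam=\gam^{-1}W$. Let $\Lam$ be a subgroup of finite index in $\Gam\cap L$, so $\Lam$ is a lattice in $L$. A plane $x$ crosses $W$ if and only if $\langle P_xw,w\rangle>0$, and then this number is $\sin^2\theta$, where $\theta\in(0,\pi/2]$ is the angle of intersection. We also call $x\cap W$ the slice of $x$. The $m$-planes crossing $W$ at a given angle form one $L$-orbit.

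A plane $Y\subseteq W$ of dimension at least $2$ is \emph{periodic} if its stabilizer in $\Lam$ acts on it with finite covolume. This is equivalent to local finiteness of $\Lam Y$ \cite[\S3.1]{BFMS}. There are countably many periodic planes, and those other than $W$ are called \emph{proper}. A plane in $W$ is \emph{generic} if no proper periodic plane contains it. We use the same words in each $W_\gam$. If a closed plane $x$ of dimension at least $3$ crosses $W$, then its slice is periodic. Only finitely many translates of $x$ contain this slice, so the stabilizer of $x$ in $\Lam$ acts on it with finite covolume.

Write $\Sym_0(V_x)$ for the space of traceless self-adjoint endomorphisms of $V_x\otimes\bbC$. We use the following standard facts; see \cite{CG} for (b) and (c).
\begin{itemize}
\item[(a)] If $\dim x\ge2$, then $\Sym_0(V_x)$ and $V_x\otimes\bbC$ are inequivalent irreducible $L_x$-modules. The algebra $\fg$ is simple, and $\fg/\fl\cong V_W\otimes\bbC$, so $\fl$ is a maximal subalgebra.
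\item[(b)] A closed connected subgroup of $G$ that contains $L_I$, where $\dim I\ge2$, is the product of $L_Y$ and a compact group fixing $Y$ pointwise, for a unique plane $Y\supseteq I$.
\item[(c)] A discrete group of isometries of a plane $Y$ either fixes a point of $\partial Y$, or preserves a smaller plane, or has Zariski closure containing $L_Y$.
\end{itemize}
By (a), a subgroup of $G$ containing $\Lam$ is Zariski dense as soon as it does not preserve $W$.

\section{Finding generic slices and arithmeticity}

In \S\ref{ssec:sweep} we record how a plane can be moved along one hyperplane to cross another. In \S\ref{ssec:dynamics} we collect what is needed from homogeneous dynamics on $\Lam\backslash L$, and in \S\ref{ssec:deduce} we reduce Theorem \ref{thm:main} to Theorem \ref{thm:super}.

\subsection{Moving a plane along a hyperplane}\label{ssec:sweep}

Fix a translate $W'\ne W$ of $W$ under $\Gam$. Choose upper half-space coordinates in which $\partial\bbH^n=\bbR^{n-1}\cup\{\infty\}$, $\partial W$ is given by $\xi_{n-1}=0$, and $W'$ meets the side $\xi_{n-1}>0$. For $3\le m<n$ and $\theta\in[0,\pi/2]$, let $x_\theta$ be the $m$-plane bounded by
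\[
e_{n-1}+\operatorname{span}\big(e_1,\dots,e_{m-2},\ \cos\theta\,e_{n-2}+\sin\theta\,e_{n-1}\big).
\]
For $\theta>0$ it crosses $W$ at angle $\theta$, while $x_0$ is tangent to $W$ at infinity. Including $x_0$ lets us treat arbitrarily small angles uniformly.

\begin{lemma}\label{lem:sweep}
Let $Y$ and $Y'$ be hyperplanes in a plane $Z$, and let $x\subseteq Z$ be a plane of dimension at least $3$ that crosses $Y$. The set of $h\in L_Y$ for which $hx$ crosses $Y'$ is open and nonempty. For every plane $Y''\subsetneq Y'$, those $h$ in this set with $hx\cap Y'\subseteq Y''$ form a nowhere dense subset. The same holds for $(Z,Y,Y',x)=(\bbH^n,W,W',x_0)$.
\end{lemma}

\begin{proof}
Let $f:Z\to\bbR$ be the signed distance to $Y$. The group $L_Y$ is transitive on each level set of $f$. The restriction of $f$ to $x$ has no critical point, and it takes all real values, or all positive values in the case of $x_0$. Hence the action map $L_Y\times x\to Z$ is a submersion whose image contains a point $q\in Y'$.

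The stabilizer of $q$ in $L_Y$ acts on $T_qZ$ as the group of rotations about $\nabla f$. The tangent space of a plane $hx$ through $q$ lies neither in $\bbR\nabla f$ nor in $(\nabla f)^\perp$, so its rotates span $T_qZ$. One of the rotated planes therefore crosses $Y'$, and crossing is an open condition. Finally, the condition $hx\cap Y'\subseteq Y''$ is relatively closed. If it held on an open set, the submersion would show that $Y''$ contains an open subset of $Y'$.
\end{proof}

\subsection{Dynamics inside the hypersurface}\label{ssec:dynamics}

We quote two results. The first is \cite[Thm.\ 3]{DM}, applied to a nonnegative function supported in $\Lam O$.

\begin{thm}[Dani--Margulis]\label{thm:DM}
Let $U<L$ be a one-parameter unipotent subgroup, let $K\subseteq\Lam\backslash L$ be compact, and let $O\subseteq L$ be open and nonempty. There are finitely many closed connected subgroups $S_i\ne L$, each meeting $\Lam$ in a lattice, with the following property. If an orbit $\Lam lU$ meets $K$ and misses $\Lam O$, then $lUl^{-1}\subseteq\lam S_i\lam^{-1}$ for some $i$ and some $\lam\in\Lam$.
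\end{thm}

\begin{thm}[Ratner, Mozes--Shah]\label{thm:MS}
Let $I_j$ be a convergent sequence of periodic planes. After passing to a subsequence, there is a closed connected subgroup $S\le L$ containing every $L_{I_j}$ such that $\Del=\Lam\cap S$ is a lattice in $S$ and every element of $S$ is the limit of a sequence $\delta_jh_j$ with $\delta_j\in\Del$ and $h_j\in L_{I_j}$.
\end{thm}

To obtain this formulation, write $I_j=l_jI$ with $l_j\to1$. The closure of $\Lam l_jL_I$ carries an $L_I$-ergodic homogeneous probability measure $\mu_j$ \cite{Ratner}. A subsequence converges to the homogeneous probability measure on an orbit $\Lam S$; see \cite{MS} and \cite[\S3.1]{BFMS}. Move $\Lam l_j$ slightly within the support of $\mu_j$, so that it becomes generic for a unipotent subgroup of $L_I$. This does not change $l_jI$, since $\Lam I_j$ is locally finite. By \cite[Thm.\ 1.1]{MS}, the support of $\mu_j$ lies in $\Lam Sl_j$ for large $j$. Thus $L_{I_j}\subseteq S$, and the measures $\mu_jl_j^{-1}$ equidistribute in $\Del\backslash S$.

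By (b), the group $S$ is the product of $L_Y$ and a compact group, where $Y$ is a periodic plane containing every $I_j$. We call $Y$ the \emph{carrier} of the subsequence.

\begin{lemma}\label{lem:hit}
Let $3\le m<n$ and let $O\subseteq L$ be open and nonempty. There is a finite union $\calE_O$ of $\Lam$-orbits of proper periodic planes with the following property. If an $m$-plane $x$ crosses $W$ at angle $\theta$, and its slice lies in no member of $\calE_O$, then $\Lam x$ meets $Ox_\theta$. In particular, $\Lam x$ is dense in $Lx$ if the slice of $x$ is generic.
\end{lemma}

\begin{proof}
Let $U$ be the group of translations along $e_1$, which preserves every $x_\theta$. Let $K$ be the part of $\Lam\backslash L$ over the complement of disjoint cusp neighborhoods. A horocycle contained in a horoball has the same base point as the horoball, so $\Lam lU$ meets $K$ unless $l(\infty)$ is one of the countably many cusps of $\Lam$. Take the groups $S_i$ from Theorem \ref{thm:DM}. Those of the form described in (b) determine proper periodic planes, and we let $\calE_O$ be the union of their orbits.

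Let $x=lx_\theta$ have slice $I$, so that $lUl^{-1}\subseteq L_I$, and suppose that $\Lam x$ misses $Ox_\theta$. Then $\Lam hlU$ misses $\Lam O$ for every $h\in L_I$. For a residual set of $h$ the point $hl(\infty)$ is not a cusp, and so $hlUl^{-1}h^{-1}$ lies in some $\lam S_i\lam^{-1}$. By Baire's theorem one pair $(\lam,i)$ serves for an open set of $h$, and then for all $h$ by analyticity. These conjugates of $U$ generate $L_I$. Hence $L_I\subseteq\lam S_i\lam^{-1}$, and $I$ lies in a member of $\calE_O$.
\end{proof}

Call a plane \emph{anchored} if it crosses two $\Gam$-translates of $W$ in different slices. This condition is open and $\Gam$-invariant. An anchored plane is spanned by the two slices.

\begin{lemma}\label{lem:compact}
Let $3\le m<n$. There are a compact set $\calK$ of anchored $m$-planes and a finite union $\calE$ of $\Lam$-orbits of proper periodic planes such that every $m$-plane crossing $W$ either has its slice in a member of $\calE$ or has a $\Lam$-translate in $\calK$.
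\end{lemma}

\begin{proof}
A plane $x$ with a generic slice is anchored. Indeed, we may assume that the slice is on $W$. Then $\Lam x$ is dense in $Lx$, and by Lemma \ref{lem:sweep} the orbit $Lx$ contains a plane crossing $W'$ in a slice that does not lie in $W$.

For each $\theta\in[0,\pi/2]$, Lemma \ref{lem:sweep} and Baire's theorem give $l\in L$ such that $lx_\theta$ crosses $W'$ in a generic slice. So there are compact neighborhoods $O$ of $l$ and $J$ of $\theta$ such that $\bigcup_{\theta'\in J}Ox_{\theta'}$ consists of anchored planes. Finitely many of the sets $J$ cover $[0,\pi/2]$. Let $\calK$ be the union of the corresponding sets of planes, and apply Lemma \ref{lem:hit} to the interiors of the corresponding sets $O$.
\end{proof}

Let $\calC_m$ be the closure of the set of closed $m$-planes. It is $\Gam$-invariant.

\begin{prop}\label{prop:equiv}
The following are equivalent:
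\begin{enumerate}
\item[(i)] condition (3) of Theorem \ref{thm:main};
\item[(ii)] for some $3\le m<n$ and some $\theta\in[0,\pi/2]$, we have $Lx_\theta\subseteq\calC_m$;
\item[(iii)] for some $3\le m<n$, we have $Lx_\theta\subseteq\calC_m$ for all sufficiently small $\theta>0$.
\end{enumerate}
\end{prop}

\begin{proof}
Assume (i), and enumerate the $\Lam$-orbits of proper periodic planes. For some $m\ge3$ there are closed $m$-planes $\Pi_j$ crossing $W$ whose slices lie in no member of the first $j$ orbits. We may assume that their angles $\theta_j$ converge to $\theta$. For any nonempty open $O\subseteq L$, Lemma \ref{lem:hit} shows that $\Lam\Pi_j$ meets $Ox_{\theta_j}$ for large $j$. This gives (ii).

Assume (ii), and let $w'$ be a unit normal of $W'$. The continuous function $y\mapsto\langle P_yw',w'\rangle$ on the connected set $Lx_\theta$ takes a positive value by Lemma \ref{lem:sweep}. It also takes a nonpositive value, because $L$ can shrink $\partial x_\theta$ toward a point of $\partial W\smallsetminus\partial W'$. So planes in $Lx_\theta$ cross $W'$ at all sufficiently small angles. By Lemma \ref{lem:sweep}, a dense set of these angles is attained by planes whose slice on $W'$ is generic. Translate $W'$ to $W$ and apply the last assertion of Lemma \ref{lem:hit}. Since $\calC_m$ is closed, (iii) follows.

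If (i) fails, the slices of all closed $m$-planes lie in members of a locally finite family of proper planes of $W$. The same is then true for all planes in $\calC_m$ that cross $W$, so (iii) fails.
\end{proof}

\subsection{The proof of Theorem \ref{thm:main}}\label{ssec:deduce}

Suppose that (3) holds. Then $\Lam\backslash W$ has infinitely many maximal geodesic submanifolds of dimension at least $2$, and so $\Lam$ is arithmetic by \cite[Thm.\ 1.1]{BFMS}. After passing to a subgroup of finite index, we obtain a totally real field $k_0\subset\bbR$ and a $k_0$-form of the Lie algebra of $L$ that is compact at every other real place. This form has a basis $X_1,X_2,\dots$ in which $\Ad\Lam$ has entries in the ring of integers of $k_0$. When $\dim W=3$, we use here that $\Lam\backslash W$ contains a geodesic surface \cite[\S\S9.5, 10.2]{MR}.

\begin{lemma}\label{lem:dichotomy}
Assume (3), and let $\sigma:\bbC\to\Omega$ be as in Theorem \ref{thm:super}. If $\Omega=\bbC$ and $\sigma$ is the identity on $k_0$, then there is $\phi\in\Aut(\fl)$ with
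\begin{equation}\label{eq:phi}
\Ad\sigma(\lam)\circ\phi=\phi\circ\Ad\lam\quad\text{on $\fl$, for all }\lam\in\Lam.
\end{equation}
In all other cases $\sigma(\Lam)$ is bounded.
\end{lemma}

\begin{proof}
The algebra $\fl$ is defined over $\bbQ$. The matrix of $\Ad\sigma(\lam)$ in the basis $\sigma(X_i)$ is obtained by applying $\sigma$ to the matrix of $\Ad\lam$ in the basis $X_i$. In the first case put $\phi(X_i)=\sigma(X_i)$. In the other cases these matrices lie in a compact real group or have $p$-adically integral entries.
\end{proof}

Theorem \ref{thm:super} follows from this lemma and the next two propositions, which are proved in \S\ref{sec:proof}. In both, $\Gam$ is Zariski dense and satisfies (3).

\begin{prop}\label{prop:bounded}
If $\Gam$ is finitely generated and $\sigma(\Lam)$ is bounded, then $\sigma(\Gam)$ is bounded.
\end{prop}

\begin{prop}\label{prop:extends}
If $\Omega=\bbC$ and \eqref{eq:phi} holds, then there is $\chi\in\Aut(\fg)$ with $\Ad\sigma(\gam)=\chi\circ\Ad\gam\circ\chi^{-1}$ for all $\gam\in\Gam$.
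\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\Gam$ lies in an arithmetic lattice. Its commensurator is dense in $G$, and the translates of $W$ under the commensurator have finite volume modulo the lattice. They are therefore closed planes for $\Gam$, which gives (2). Clearly (2) implies (3).

Assume (3), fix $\gam\in\Gam$, and put $t=\Tr\Ad\gam$. Let $\Gam_1$ be generated by $\Lam$, $\gam$, and one element of $\Gam$ that does not preserve $W$. This group is finitely generated and Zariski dense. It satisfies (3), because closed planes for $\Gam$ are closed for $\Gam_1$. By Proposition \ref{prop:extends}, every automorphism of $\bbC$ over $k_0$ fixes $t$, so $t\in k_0$. Every embedding of $k_0$ into $\Omega$ extends to an isomorphism $\bbC\to\Omega$. Proposition \ref{prop:bounded}, applied to $\Gam_1$, thus shows that $t$ is integral at every finite place, and that $|\sigma(t)|\le\dim\fg$ at every real place $\sigma$ other than the given one.

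We now use Vinberg's theorem \cite{Vinberg}: if the adjoint traces of a Zariski dense group lie in the ring of integers of $k_0$, then its adjoint representation preserves a $k_0$-structure and a lattice over the integers of $k_0$ in that structure. Hence the Zariski closure $\mathbf G$ of $\Ad\Gam$ is a $k_0$-group, and $\Ad\Gam$ lies in an arithmetic subgroup of $\mathbf G(k_0)$. At every other real place, $\Ad\Gam$ is absolutely irreducible with bounded traces, so it is bounded. It is also Zariski dense, so $\mathbf G$ is compact there. The arithmetic subgroup therefore defines an arithmetic lattice in $G$ that contains $\Gam$.
\end{proof}

\section{Proof of Theorem \ref{thm:super}}\label{sec:proof}

In this section we assume (3), and we fix $m$ as in Proposition \ref{prop:equiv}(iii).

\subsection{Boundedness: the proof of Proposition \ref{prop:bounded}}\label{ssec:bounded}

Suppose for a contradiction that $\Gam$ is finitely generated, that $\sigma(\Lam)$ is bounded, and that $\sigma(\Gam)$ is not. For a plane $x$ put $p(x)=\sigma(P_x)$.

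\begin{lemma}\label{lem:field}
There is a local field $E\subseteq\Omega$ containing the entries of $\sigma(\Gam)$ and those of $p(\Pi)$ for every anchored closed $m$-plane $\Pi$.
\end{lemma}

\begin{proof}
Only the case $\Omega=\overline{\bbQ}_p$ needs an argument. The entries of $\Gam$ generate a finitely generated field $k$, so $\sigma(k)$ lies in a finite extension of $\bbQ_p$. The stabilizer $\Gam_\Pi$ of $\Pi$ has subgroups acting with finite covolume on two slices that span $\Pi$. By (c), it is irreducible on $V_\Pi\otimes\bbC$. It is unbounded on this space and bounded on the orthogonal complement. So $V_\Pi\otimes\bbC$ is one of the at most $n+1$ isotypic components of $V\otimes\bbC$ under $\Gam_\Pi$. These are permuted by $\Aut(\bbC/k)$. Hence $P_\Pi$ is defined over an extension of $k$ of degree at most $n+1$. A $p$-adic field has only finitely many extensions of such degree.
\end{proof}

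The group $\Gam$ acts on self-adjoint matrices over $E$ by $\gam\cdot u=\sigma(\gam)u\sigma(\gam)^{-1}$, and $p(\gam x)=\gam\cdot p(x)$. Fix a $\Lam$-invariant norm $|\cdot|$ on these matrices.

Take $\calK$ and $\calE$ from Lemma \ref{lem:compact}. Call a plane of any dimension \emph{good} if it crosses $W$ and its slice lies in no member of $\calE$. In particular $\bbH^n$ is good. Since $\calE$ is locally finite, goodness is an open condition. Say that a pair $(x,u)$, consisting of a plane and a self-adjoint matrix over $E$, is \emph{$R$-bounded} if
\[
|\gam\cdot u|\le R\quad\text{for all $\gam\in\Gam$ such that $\gam x$ is good.}
\]
It is \emph{bounded} if this holds for some $R$. The set of $R$-bounded pairs is closed and $\Gam$-invariant. For fixed $x$, the matrices $u$ such that $(x,u)$ is bounded form a vector space.

We note that
\begin{equation}\label{eq:scalar}
\text{if $(\bbH^n,u)$ is bounded, then $u$ is scalar.}
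\end{equation}
Otherwise the traceless matrices with bounded $\Gam$-orbit would form a nonzero invariant subspace. By (a) and Zariski density it would contain all traceless self-adjoint matrices, and $\sigma(\Gam)$ would be bounded.

The next lemma passes boundedness from a plane to the larger plane that it sweeps out.

\begin{lemma}\label{lem:spread}
Let $x$ be a plane of dimension at least $3$ that crosses $W$, let $Y$ be a periodic plane containing its slice, and let $Z$ be the span of $Y$ and $x$. Suppose that $\Del\le\Lam$ preserves $Z$ and acts on it as a lattice in $L_Y$. Then for a residual set of $y\in L_Yx$, and for every $u$, boundedness of $(y,u)$ implies boundedness of $(Z,u)$.
\end{lemma}

\begin{proof}
Let $C$ be the closure of $\sigma(\Del)$, a compact group. The image of $\Del$ in $L_Y\times C$ is a lattice with dense projection to $C$, so $L_Y$ is ergodic on the quotient. The stabilizer of $x$ in $L_Y$ is not compact, so it is ergodic as well by Moore's theorem. By duality, $\Del$ is ergodic on $L_Yx\times C$, and a residual set of points have dense orbit. Right translations of $C$ commute with this action. Hence $(y,1)$ has dense orbit for a residual set of $y$.

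Take such a $y$, and suppose that $(y,u)$ is $R$-bounded. For any $y'\in L_Yx$ there are $\delta_i\in\Del$ with $\delta_iy\to y'$ and $\sigma(\delta_i)\to1$. So $(y',u)$ is $R$-bounded. Now suppose that $\gam Z$ is good. Then $Z\cap W_\gam$ is a hyperplane of $Z$ that lies in no member of $\gam^{-1}\calE$. Lemma \ref{lem:sweep} and Baire's theorem give $y'\in L_Yx$ such that $\gam y'$ is good. Therefore $|\gam\cdot u|\le R$.
\end{proof}

\begin{lemma}\label{lem:generic}
Let $x$ cross $W$ in a generic slice, where $3\le\dim x<n$. If $(x,u)$ is bounded, then $u$ is scalar.
\end{lemma}

\begin{proof}
Take $y\in Lx$ as in Lemma \ref{lem:spread}, with $Y=W$ and $\Del=\Lam$. By Lemma \ref{lem:hit} there are $\lam_i\in\Lam$ with $\lam_ix\to y$, and we may assume that $\sigma(\lam_i)$ converges to some $c$. Then $(y,cuc^{-1})$ is bounded, hence so is $(\bbH^n,cuc^{-1})$. Now apply \eqref{eq:scalar}.
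\end{proof}

We will contradict Lemma \ref{lem:generic}. By Proposition \ref{prop:equiv} there are closed $m$-planes $\Pi_j$ converging to a plane $\Pi_\infty$ that crosses $W$ in a generic slice. As we saw in the proof of Lemma \ref{lem:compact}, $\Pi_\infty$ is anchored. So we may assume that every $\Pi_j$ is good and anchored.

\medskip
\noindent\textbf{Step 1: extremal lifts.} Put
\[
N_j=\max\big\{|p(y)|\ :\ y\in\Gam\Pi_j,\ y\text{ is good}\big\}.
\]
The maximum exists, because the norm is $\Lam$-invariant, every good $m$-plane has a $\Lam$-translate in $\calK$, and $\Gam\Pi_j\cap\calK$ is finite.

Consider sequences $x_j\in\Gam\Pi_j$, indexed by an infinite set of $j$. Call such a sequence \emph{high} if $\inf_j|p(x_j)|/N_j>0$ and $x_j$ converges to a plane that crosses $W$ and some $W_\gam$ in different slices. High sequences exist. To get one, choose maximizers in $\calK$, pass to a convergent subsequence, and translate by a fixed element of $\Gam$.

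Let $x_j\to x$ be high. Choose $a_j\in E$ so that, along a subsequence, $a_jp(x_j)$ converges to a nonzero matrix $u$. Then $|a_j|N_j$ is bounded. If $\gam x$ is good, so is $\gam x_j$ for large $j$, and then $|\gam\cdot a_jp(x_j)|\le|a_j|N_j$. Therefore
\begin{equation}\label{eq:high}
(x,u)\text{ is bounded.}
\end{equation}
The matrix $u$ is not scalar, since its rank is between $1$ and $m+1\le n$. If the slice of $x$ were generic we would be done. The remaining steps deal with the possibility that it is not.

\medskip
\noindent\textbf{Step 2: the extremal lifts lie in one plane.} The slices on $W$ of a high sequence are periodic and converge, so Theorem \ref{thm:MS} applies to a subsequence. Among all high sequences $x_j\to x$ whose slices satisfy the conclusion of that theorem, choose one whose carrier $Y$ has the largest dimension. Let $S$ and $\Del$ be as in the theorem, let $Z$ be the span of $Y$ and $x$, and let $W_\gam$ be the second hyperplane crossed by $x$.

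Let $s\in S$ be so close to the identity that $sx$ crosses $W$ and $W_\gam$ in different slices. Then $Y=sZ\cap W$ and $Y_s=sZ\cap W_\gam$ are distinct hyperplanes of $sZ$. By Lemma \ref{lem:sweep}, a residual set of the planes $y\in L_Ysx$ near $sx$ have the following property:
\begin{equation}\label{eq:spanning}
\text{every periodic plane of $W_\gam$ containing $y\cap W_\gam$ contains $Y_s$.}
\end{equation}
Fix such a $y$. It belongs to $Sx$, and $L_{x_j\cap W}$ preserves $x_j$. So Theorem \ref{thm:MS} gives $\delta_j\in\Del$ with $y_j=\delta_jx_j\to y$. The slices $y_j\cap W$ lie in $Y$.

The sequence $y_j$ is high, because the norm is $\Lam$-invariant, and so is the sequence $\gam y_j$. Apply Theorem \ref{thm:MS} to the slices of the latter. By the choice of $Y$, along a subsequence the slices $y_j\cap W_\gam$ lie in a periodic plane $Y'$ of $W_\gam$ with $\dim Y'\le\dim Y$. This plane contains $y\cap W_\gam$, so it contains $Y_s$ by \eqref{eq:spanning}. Since $\dim Y_s=\dim Y$, we get $Y'=Y_s$. This has two consequences.

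First, $sZ$ is the span of $Y$ and a periodic plane of $W_\gam$, so it belongs to a countable set of planes. It depends continuously on $s$, and is therefore equal to $Z$ for $s$ near the identity. Thus the connected group $S$ preserves $Z$, and $\Del$ acts on $Z$ as a lattice in $L_Y$.

Second, $y_j$ is spanned by its two slices for large $j$, and these lie in $Y$ and $Y_s$. So $y_j\subseteq Z$ along the subsequence.

Now take $s=1$, and choose $y$ to lie also in the residual set of Lemma \ref{lem:spread}. Apply \eqref{eq:high} to the sequence $y_j$, and then apply that lemma. We obtain a nonscalar matrix $u$ such that $(Z,u)$ is bounded. Since $y_j\subseteq Z$, the image of $u$ lies in $\sigma(V_Z\otimes\bbC)$. By \eqref{eq:scalar}, $Z\ne\bbH^n$.

\medskip
\noindent\textbf{Step 3: returning to a generic slice.} We first replace $u$ by a matrix whose conjugates cannot tend to zero. Write $V_Z=V_Y\oplus\bbR z$ orthogonally. As an $L_Y$-module, the space of self-adjoint endomorphisms with image in $V_Z\otimes\bbC$ has the isotypic decomposition
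\[
\Sym_0(V_Y)\ \oplus\ (V_Y\otimes\bbC)\odot z\ \oplus\ \big(\bbC P_Y+\bbC P_Z\big),
\]
where $\odot$ is the symmetric product. The first two summands are irreducible and contain elements that are not nilpotent. No nonzero element of the third is nilpotent. So every nonzero submodule contains an element that is not nilpotent. By the Borel density theorem, the span of the $\Del$-orbit of $\sigma^{-1}(u)$ is such a submodule. Nilpotence is a Zariski closed condition, so the $E$-span of $\Del\cdot u$ also contains a matrix $u'$ that is not nilpotent. The pair $(Z,u')$ is bounded, say by $R$, because $\Del$ preserves $Z$. Moreover $u'$ is singular, because $Z\neq\bbH^n$.

Write $\Pi_j=g_jy_j$ with $g_j\in\Gam$. The planes $g_jZ$ contain $\Pi_j$, so a subsequence converges to a plane $Z_\infty\supseteq\Pi_\infty$. This plane crosses $W$ in a generic slice. In particular $g_jZ$ is good for large $j$, and hence $|g_j\cdot u'|\le R$. Let $u_\infty$ be a limit of the matrices $g_j\cdot u'$. The pair $(Z_\infty,u_\infty)$ is $R$-bounded. The matrix $u_\infty$ has the same characteristic polynomial as $u'$, so it has both zero and nonzero eigenvalues and is not scalar. This contradicts Lemma \ref{lem:generic} and proves Proposition \ref{prop:bounded}. \qed

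\subsection{Extension: the proof of Proposition \ref{prop:extends}}\label{ssec:extends}

Now $\sigma\in\Aut(\bbC)$ and \eqref{eq:phi} holds. For $\gam\in\Gam$ define
\[
\psi_\gam=\Ad\sigma(\gam)^{-1}\circ\phi\circ\Ad\gam\ :\ \fl_{W_\gam}\longrightarrow\fg.
\]
By \eqref{eq:phi}, the pairs $(\delta,\sigma(\delta))$ with $\delta\in\gam^{-1}\Lam\gam$ lie in an algebraic subgroup of $\SO(V\otimes\bbC)^2$ whose Lie algebra is the graph of $\psi_\gam$. This gives the following principle.
\begin{itemize}
\item[($*$)] If the Zariski closure of $\Del\le\gam^{-1}\Lam\gam$ contains $L_I$, then the Lie algebra of the Zariski closure of $\{(\delta,\sigma(\delta)):\delta\in\Del\}$ contains the graph of $\psi_\gam$ over $\fl_I$.
\end{itemize}

\begin{lemma}\label{lem:return}
Let $\calO$ be a nonempty open set of $m$-planes crossing $W$. The elements $\lam\in\Lam$ with $\lam\calO\cap\calO\ne\emptyset$ generate a Zariski dense subgroup of $L$.
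\end{lemma}

\begin{proof}
Call this subgroup $\Del$, and choose $y\in\calO$ with generic slice $I$. By Lemma \ref{lem:hit}, $\Del y$ is dense in $Ly\cap\calO$. So $\Del I$ is dense in an open set of $(m-1)$-planes of $W$. Suppose that $\Del$ is not Zariski dense. By (c) and discreteness, it preserves a plane smaller than $W$ or fixes a null vector. In either case it commutes with a nonscalar self-adjoint endomorphism $T$ of $V_W$. The analytic function $J\mapsto\Tr(TP_J)$ on $(m-1)$-planes of $W$ is then constant. The differences $P_J-P_{J'}$ span $\Sym_0(V_W)$ by (a), so $T$ is scalar. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:common}
If $W_\gam\ne W$, then some automorphism of $\fg$ extends both $\phi$ and $\psi_\gam$.
\end{lemma}

\begin{proof}
For an $m$-plane $x$, let $F(x)\subseteq\Sym_0(V)$ consist of the matrices that commute with $\psi_\eta(\fl_{x\cap W_\eta})$ for every $\eta\in\Gam$ such that $x$ crosses $W_\eta$. From the definition of $\psi_\eta$,
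\begin{equation}\label{eq:F}
F(\delta x)=\sigma(\delta)F(x)\sigma(\delta)^{-1}\quad\text{for }\delta\in\Gam.
\end{equation}
Suppose that a closed plane $\Pi$ crosses $W_\eta$. Its stabilizer in $\eta^{-1}\Lam\eta$ acts on the slice with finite covolume, and the image of this stabilizer under $\sigma$ commutes with $\sigma(P_\Pi)$. By ($*$) and the Borel density theorem, the traceless part of $\sigma(P_\Pi)$ lies in $F(\Pi)$. So $F(\Pi)\ne0$. For any $x$, finitely many $\eta$ suffice to define $F(x)$, and all planes near $x$ cross the corresponding $W_\eta$. Thus $\dim F$ is upper semicontinuous, and $F\ne0$ on $\calC_m$.

By Proposition \ref{prop:equiv}(iii) and Lemma \ref{lem:sweep}, $\calC_m$ contains a nonempty open set of planes that cross both $W$ and $W_\gam$. Choose a plane in this set at which $\dim F$ is least. On a neighborhood $\calO$ of it, $F(x)$ is defined by a fixed finite set of $\eta$. It is then the kernel of a matrix of constant rank whose entries are rational functions of $x$. So $F$ agrees on $\calO$ with a rational map $\widetilde F$ from the complex Grassmannian of $(m+1)$-dimensional subspaces of $V\otimes\bbC$ to a Grassmannian of $\Sym_0(V)$.

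The pairs $(g,g')\in\SO(V\otimes\bbC)^2$ such that $\widetilde F(gx)=g'\widetilde F(x)g'^{-1}$ as rational maps form an algebraic group $\mathbf A$. By \eqref{eq:F}, it contains $(\delta,\sigma(\delta))$ whenever $\delta\calO$ meets $\calO$, since nonempty open sets of real planes are Zariski dense. Apply Lemma \ref{lem:return} to $W$ and to $W_\gam$, and then use ($*$). It follows that the Lie algebra of $\mathbf A$ contains the graphs of $\phi$ and $\psi_\gam$.

The domains of these two maps are distinct conjugates of the maximal subalgebra $\fl$, and so are their images. Hence the Lie algebra of $\mathbf A$ projects onto both factors. As $\fg$ is simple, it is either $\fg\oplus\fg$ or the graph of an automorphism. In the first case $F(x)$ would be a $\fg$-submodule of $\Sym_0(V)$ for $x\in\calO$. It is nonzero, and it is not the whole space because it commutes with $\phi(\fl_{x\cap W})\neq0$. This contradicts (a), so the second case holds.
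\end{proof}

We can now finish the proof. Let $r\in\Aut(\fg)$ be induced by the reflection in $W$. By (a) and Schur's lemma, the only automorphisms of $\fg$ that fix $\fl$ pointwise are $1$ and $r$. By Lemma \ref{lem:common}, $\phi$ therefore has exactly two extensions to $\fg$, say $\chi_0$ and $\chi_0r$. Suppose that $W_\gam\ne W$, and let $\chi_\gam$ extend $\phi$ and $\psi_\gam$. Both $\chi_\gam$ and $\Ad\sigma(\gam)\circ\chi_\gam\circ\Ad\gam^{-1}$ extend $\phi$, so
\[
\Ad\sigma(\gam)=\chi_0\,r^a\,(\Ad\gam)\,r^b\,\chi_0^{-1}\quad\text{for some }a,b\in\{0,1\}.
\]
Thus, for $\gam$ outside the stabilizer of $W$, the pair $(\Ad\gam,\Ad\sigma(\gam))$ lies in one of four subvarieties of $\Aut(\fg)^2$ of dimension $\dim\fg$. The set of such $\gam$ and one translate of it cover $\Gam$. So the Zariski closure of the group of all these pairs has dimension at most $\dim\fg$. Its Lie algebra projects onto both factors, since $\Gam$ and $\sigma(\Gam)$ are Zariski dense, and is therefore the graph of some $\chi\in\Aut(\fg)$. Every pair $(\Ad\gam,\Ad\sigma(\gam))$ preserves this graph, which means that $\Ad\sigma(\gam)\circ\chi=\chi\circ\Ad\gam$. This proves Proposition \ref{prop:extends}, and with it Theorem \ref{thm:super}. \qed

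\section{The corollaries and final remarks}

\subsection{The proofs of Corollaries \ref{cor:dense} and \ref{cor:ends}}

Both proofs use the following lemma on hypersurfaces that accumulate on $W$. They are not required to cross it.

\begin{lemma}\label{lem:tangent}
In the setting of Theorem \ref{thm:main}, let $\Pi_j\ne W$ be closed hyperplanes converging to $W$. Suppose either that every $\partial\Pi_j$ lies in the limit set of $\Gam$, or that all $\Pi_j$ cross $W$ in the same slice. Then $\Gam$ lies in an arithmetic lattice.
\end{lemma}

\begin{proof}
Write the unit normal of $\Pi_j$ as $a_jw+z_j$, where $a_j\to1$ and $z_j\in V_W$ is nonzero and tends to $0$. Pass to a subsequence along which the rays through $z_j$ converge to the ray through a vector $z$. Choose a loxodromic $\lam\in\Lam$ whose future null eigenvectors $\xi^\pm$ satisfy $\langle z,\xi^-\rangle\ne0$, where $\xi^+$ is expanded. For suitable $n_j\to\infty$, a subsequence of $\lam^{n_j}z_j$ converges to a nonzero multiple $\xi$ of $\xi^+$. The sign of this multiple is determined by the sign of $\langle z,\xi^-\rangle$. So $\lam^{n_j}\Pi_j$ converges to the hyperplane $x$ with normal $w+\xi$, which is tangent to $W$ at infinity.

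Horospheres that are not based at cusps are dense in the unit tangent bundle of $\Lam\backslash W$ \cite{Dalbo}. Equivalently, $\Lam\xi$ is dense in $L\xi$. Hence $Lx\subseteq\calC_{n-1}$. We may take $x$ to be the plane $x_0$ of \S\ref{ssec:sweep}, provided that the open side of $W$ containing $x$ meets a translate of $W$. The lemma then follows from Proposition \ref{prop:equiv} and Theorem \ref{thm:main}.

In the first case $\partial x$ lies in the limit set. Translates of $W$ shrink to every limit point, so some translate lies on the same side as $x$. In the second case $z$ is spacelike. Then $\langle z,\xi^-\rangle$ can be given either sign, and we can place $x$ on whichever side we wish.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dense}]
Let $W$ be a lift of the given hypersurface. There is a second finite volume hypersurface, so $\Gam$ is Zariski dense by (a). Suppose that $\Gam$ lies in no arithmetic lattice. By Theorem \ref{thm:main}, the slices of all closed hyperplanes lie in a closed nowhere dense subset of $W$. Choose $q\in W$ outside this subset. By hypothesis, there are lifts $\Pi_j\ne W$ of finite volume hypersurfaces converging to a hyperplane $\Pi$ through $q$. If $\Pi\ne W$, the slices of the $\Pi_j$ accumulate at $q$, which is impossible. So $\Pi=W$, and this contradicts Lemma \ref{lem:tangent}. For the last assertion, note that a single geodesic hypersurface is nowhere dense.
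\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ends}]
Let $D$ be the convex hull of the limit set. It is bounded by disjoint hyperplanes, which are the lifts of finitely many hypersurfaces of finite volume, and $\Gam$ is Zariski dense. If $\Gam$ lies in an arithmetic lattice, Theorem \ref{thm:main}(2) gives infinitely many geodesic hypersurfaces meeting the core.

Conversely, suppose that there are infinitely many and that $\Gam$ lies in no arithmetic lattice. Only finitely many are contained in the core \cite{LO2}, and the others cross its boundary. By Theorem \ref{thm:main}, the slices of closed hyperplanes on the components of $\partial D$ form a locally finite family with finitely many $\Gam$-orbits. So there are distinct closed hyperplanes $\Pi_j$ that cross one component $W$ in the same slice $Y$. We may assume that they converge to a hyperplane $\Pi$, and $\Pi\ne W$ by Lemma \ref{lem:tangent}. If $\Pi$ crossed a second component of $\partial D$, the slices of the $\Pi_j$ on that component would be eventually constant, and so would the $\Pi_j$. Hence one of the two halves $\Pi^+$ into which $Y$ divides $\Pi$ lies in $D$.

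To see that this is impossible, let $\widehat\Gam$ be the orientation preserving subgroup of the group generated by $\Gam$ and the reflections in the components of $\partial D$. It is a lattice, and $\widehat\Gam\backslash\bbH^n$ is the double of the core. Suppose that $\Pi$ has finite volume modulo $\widehat\Gam$. Then its stabilizer moves $Y$ into the interior of $\Pi^+$. So $\Pi^+$ has points on both sides of a $\widehat\Gam$-translate of $W$, whereas $D$ lies on one side of each such translate. Suppose instead that $\Pi$ has infinite volume modulo $\widehat\Gam$. The Baire argument in the proof of Lemma \ref{lem:hit}, applied to the lattice $\widehat\Gam<G$, shows that a residual set of horocycles in $\Pi$ have dense image in the double. Some of these lie in $\Pi^+$, but the image of $D$ is only half of the double. Both cases give a contradiction.
\end{proof}

\subsection{Final remarks and questions}

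The hypersurface $N$ cannot be omitted from the equivalence of (1) and (2) in Theorem \ref{thm:main}. For a Schottky group whose limit set has dimension less than $1$, almost every hyperplane has boundary disjoint from the limit set and so is closed, and such a group can have transcendental traces. The next example shows that the dimension bound in (3) is also sharp.

\begin{ex}\label{ex:surfaces}
Let $\Lam<L$ be a torsion-free cocompact lattice, and let $\Lam_1<\Lam$ be a Schottky subgroup that is Zariski dense in $L$ and has limit set of dimension less than $1/2$. The axes of the elements of $\Lam_1$ project into a compact subset of $\Lam\backslash W$ of dimension less than $2$, so they miss an embedded ball. Choose two small half-spaces $D_\pm\subset\bbH^n$ with disjoint closures, away from $W$, that project orthogonally close to the center of a lift of this ball. Choose $g\in G$ taking the exterior of $D_-$ to the interior of $D_+$. After a perturbation, $\Tr\Ad g$ is transcendental.

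By Klein's combination theorem, $\Gam=\langle\Lam,g\rangle$ is discrete, and every element outside $\Lam$ moves the complement of $\Lam(D_+\cup D_-)$ off itself. The $2$-planes perpendicular to $W$ along the axes of $\Lam_1$ lie in this complement, at a definite distance from its boundary. They have locally finite $\Lam$-orbits, so they are closed. Their slices are the axes of $\Lam_1$, and by Zariski density these do not all lie in a locally finite union of proper planes of $W$. But $\Gam$ lies in no arithmetic lattice.
\end{ex}

Our proof needs unipotent elements acting on the slices, so it leaves the following open.

\begin{qtn}
Does a complete hyperbolic $3$-manifold cover an arithmetic orbifold if the tangent planes of its closed geodesic surfaces are dense?
\end{qtn}

\begin{qtn}
Does Theorem \ref{thm:main} have an analogue when $N$ has dimension $k<n-1$, for submanifolds of dimension at least $n-k+2$ that are transverse to $N$?
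\end{qtn}

\end{document}
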